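\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Shock-free propagation of solitary waves over exponentially long times in periodic nonlinear acoustic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies one-dimensional nonlinear sound waves in a smooth periodic medium without dissipation. The setting includes the compressible Euler equations with periodic entropy, nonlinear elastic bars, and the inviscid Westervelt equation. In a homogeneous medium, a pulse of amplitude $\ve^2$ and width $\ve^{-1}$ forms a shock in time $O(\ve^{-3})$. Computations going back to LeVeque and Yong indicate that periodic media instead carry solitary waves that do not break. We prove that small solitary waves persist as classical solutions, and keep their shape, up to time $e^{c/\ve}$. The conclusion holds for an open set of initial data. The proof freezes the nonlinearity into the coefficient of the highest time derivative and measures regularity in time only. A linear stability estimate in a weak norm is then combined with a bound for the differentiated nonlinear problem along characteristics.
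\end{abstract}

\section{Introduction}

Sound of finite amplitude steepens as it travels. In a homogeneous lossless medium, a smooth compressive pulse develops a shock after a time inversely proportional to its initial slope \cite{Lax,John}. Periodic media, such as laminated solids and stratified gases, appear to behave differently. Repeated reflections make long waves dispersive \cite{SS}, and this dispersion can balance the steepening. The governing equations are nevertheless hyperbolic conservation laws, with no term that regularizes short waves.

We consider this competition for an acoustic pressure $p(t,x)$ satisfying
\begin{subequations}\label{eq:main}
\begin{align}
\pp_t^2G(x,p)-\pp_x^2p&=0,\qquad (t,x)\in(0,T)\times\R,\\
p(0,\cdot)=p_0,\qquad \pp_tp(0,\cdot)&=p_1 .
\end{align}
\end{subequations}
The function $G$ is smooth, $1$-periodic in $x$, holomorphic in $p$ in a disc about $0$, and real for real $p$. With $\langle\cdot\rangle$ denoting the mean over $\T=\R/\mathbb Z$, we assume
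\begin{equation}\label{eq:G}
G(x,p)=a(x)p+g(x,p)p^2,\qquad a>0\text{ is not constant},\qquad \bar g:=\langle g(\cdot,0)\rangle\neq0 .
\end{equation}
We scale time so that $\langle a\rangle=1$. Up to scaling, the following models have this form.
\begin{itemize}
\item[(i)] The Euler equations of a polytropic gas with exponent $\Gamma$, in the Lagrangian mass coordinate. Here $G=V(x)(1-(1+p)^{-1/\Gamma})$, where $V$ is the specific volume at rest. Every smooth, periodic, nonconstant entropy satisfies \eqref{eq:G}.
\item[(ii)] The elastic bar of \cite{LY} with smooth nonconstant impedance $Z$. In the mass coordinate, $G=Z(x)^{-2}\log(1+p)$, where $p$ is the stress.
\item[(iii)] The Westervelt equation $(1-2\beta u_t)u_{tt}=(c^2u_y)_y$ with nonconstant $c(y)$ and with $\beta(y)$ of nonzero mean. Here $p=u_t$, $dx=c^{-2}dy$ and $G=c^2(p-\beta p^2)$.
\end{itemize}

Earlier work on \eqref{eq:main} is partly computational and partly analytical. Among the computational studies, Majda, Rosales and Schonbek \cite{MRS} found in an asymptotic model that reflection by a periodic entropy field can oppose breaking. LeVeque and Yong \cite{LY} discovered solitary waves in layered elastic media and derived a formal dispersive model for them. Ketcheson and LeVeque \cite{KL} gave numerical evidence that no shocks form at small amplitude, and Ketcheson and Russo \cite{KR} observed the same phenomenon for the Euler equations. Among the rigorous results, Riccati equations along characteristics give blow-up when the compression is strong compared with the variation of the medium \cite{CY,CPZ}. Temple and Young \cite{TY} constructed shock-free solutions that are periodic in space and time, and hence not localized. More is known for lattices, where shocks are not an issue. Small solitary waves of monatomic chains are stable \cite{FP}, polyatomic chains follow the Korteweg--de Vries (KdV) equation for times of order $\ve^{-3}$ \cite{GMWZ}, and diatomic chains carry traveling waves with small oscillatory tails \cite{FW}. To our knowledge, it has remained open whether the solitary waves seen in \cite{LY,KL,KR} correspond to shock-free solutions of \eqref{eq:main} far beyond the breaking time scale $\ve^{-3}$.

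Our aim is to answer this question for small waves in smooth media. We show that \eqref{eq:main} has classical solutions with
\begin{equation}\label{eq:result}
p(t,x)=-\frac{3\mu}{2\bar g}\,\ve^2\operatorname{sech}^2\frac{\ve(t-\sigma x)}2+O(\ve^3),\qquad 0\le t\le e^{c/\ve},\quad x\in\R,
\end{equation}
where $\mu>0$ depends only on $a$, and $\sigma=1-\mu\ve^2/2+O(\ve^4)$.

The starting point is the analysis by Wang and Zhang \cite{WZ} of an energy-based discontinuous Galerkin method for the Westervelt equation. They freeze the nonlinearity into the coefficient $A(t,x)$ of the highest time derivative and differentiate in time only. The energies then grow only through $A_t/A$, whatever the spatial variation of the medium. They close the nonlinear argument by bounding a strong norm while comparing solutions in a weaker one. Their condition $\|A_t/A\|_{L^1L^\infty}<1$ would restrict \eqref{eq:result} to $t\lesssim\ve^{-3}$, and we remove this restriction by two changes. We place the weak norm half a time derivative below the energy, where the term $A_t$ cancels at high frequencies; this is the conservation of wave action \cite{Whitham}. For the strong norm, we integrate $A_t/A$ along characteristics, which cross the wave and leave it.

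The paper makes three contributions. First, we construct a localized traveling wave with an exponentially small residual, without any symmetry assumption on the medium. Second, we prove that the linearization about this wave obeys polynomial bounds over exponentially long times. At low frequencies we use the exponential weights of Pego and Weinstein \cite{PW} and a long-wave limit in the manner of \cite{FP}. Third, we prove nonlinear stability and the absence of shocks up to time $e^{c/\ve}$ (Theorem~\ref{thm:main}). We do not prove existence for all time, and discontinuous layers are not covered.

Section~\ref{sec:wave} sets up the energy identity and the traveling wave. Section~\ref{sec:linear} treats the linearized problem, and Section~\ref{sec:nonlinear} the nonlinear one. The construction of the wave is carried out in the Appendix.

\section{Traveling-wave formulation}\label{sec:wave}

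For a given positive coefficient $A(t,x)$, the potential form of the linearization of \eqref{eq:main} is
\begin{equation}\label{eq:frozen}
\pp_t(A\phi_t)-\phi_{xx}=f .
\end{equation}
Its finite-energy solutions satisfy
\begin{equation}\label{eq:energy}
\frac{d}{dt}\int_\R A\phi_t^2+\phi_x^2\,dx=-\int_\R A_t\phi_t^2\,dx+2\int_\R f\phi_t\,dx .
\end{equation}
We now construct the wave that determines $A$. Throughout, $C$ and $c$ are positive constants depending only on $G$, the notation $\lesssim$ hides such a constant, and $\ve>0$ is sufficiently small.

\subsection{The cell operator}

On $\T$, let
\[
H(\theta,\omega):=-(\pp_x+i\theta)^2-\omega^2a(x),\qquad \Pi v:=\langle v\rangle .
\]
Let $\mu>0$ be the mean square of the mean-zero primitive of $a-1$.

\begin{lemma}\label{lem:cell}
For complex $(\theta,\omega)$ near the origin and $\theta^2\ne K(\omega)^2$,
\begin{equation}\label{eq:cell}
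H(\theta,\omega)^{-1}=\frac{N_0(\theta,\omega)}{\theta^2-K(\omega)^2},\qquad K(\omega)=\omega+\frac\mu2\omega^3+O(\omega^5).
\end{equation}
Here $K$ is holomorphic, odd, and real on the real axis. The operator $N_0:H^j(\T)\to H^{j+2}(\T)$, $j=0,1$, is holomorphic near the origin, and $N_0(0,0)=\Pi$.
\end{lemma}

\begin{proof}
The block $H^\perp=(1-\Pi)H(1-\Pi)$ equals $-\pp_x^2$ at the origin, so it has a holomorphic inverse on mean-zero functions nearby. Its Schur complement is
\[
\Delta=\theta^2-\omega^2-\omega^4\big\langle(a-1)(H^\perp)^{-1}(a-1)\big\rangle ,
\]
and the last mean equals $\mu$ at the origin. The off-diagonal blocks are $O(\omega^2)$, so $\Delta H^{-1}$ is holomorphic and equals $\Pi$ at the origin. The function $\Delta$ is real for real arguments and even in $\omega$. It is even in $\theta$ because the transpose of $H(\theta,\omega)$ is $H(-\theta,\omega)$. By the implicit function theorem in $(\theta^2,\omega^2)$, $\Delta$ is $\theta^2-K^2$ times a holomorphic factor equal to $1$ at the origin, with $K^2=\omega^2+\mu\omega^4+O(\omega^6)$.
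\end{proof}

Define the slowness of the wave by
\[
\sigma=\sigma(\ve):=K(i\ve)/(i\ve)=1-\mu\ve^2/2+O(\ve^4).
\]
Then $K(\omega)^2-\sigma^2\omega^2$ is $\omega^2(\omega^2+\ve^2)$ times a holomorphic function of $(\omega,\ve)$ equal to $\mu$ at the origin. Hence there is a holomorphic $N(\omega,\ve):H^j(\T)\to H^{j+2}(\T)$ with
\begin{equation}\label{eq:N}
H(-\sigma\omega,\omega)N(\omega,\ve)=\omega^2(\omega^2+\ve^2),\qquad N(0,0)=-\Pi/\mu .
\end{equation}
For real arguments, $N(\omega,\ve)$ is self-adjoint on $L^2(\T)$, and its complex conjugate is $N(-\omega,\ve)$.

\subsection{The approximate solitary wave}

We use the notation
\[
\xi=t-\sigma x,\qquad X=\ve\xi,\qquad D=-i\pp_X,\qquad \mathcal D=\pp_x-\sigma\pp_\xi ,
\]
where in $\mathcal D$ the derivative $\pp_x$ is taken at fixed $\xi$. A hat denotes the Fourier transform in $X$. Let $\mathcal A_{b,\rho}$ be the space of functions $U(x,X)$ on $\T\times\R$ such that $\hat U(\zeta)$ is holomorphic for $|\Im\zeta|<b$ and
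\[
\|U\|_{b,\rho}:=\sup_{|y|<b}\int_\R e^{\rho|r|}\|\hat U(r+iy)\|_{H^1(\T)}\,dr<\infty .
\]
This is a Banach algebra, and bounded holomorphic Fourier multipliers on the strip act boundedly on it. Moreover, $|\pp_X^jU|\le C_j\|U\|_{b,\rho}e^{-b|X|}$. The KdV profile
\[
Q(X)=-\frac{3\mu}{2\bar g}\operatorname{sech}^2\frac X2,\qquad Q-Q''+\frac{\bar g}\mu Q^2=0,
\]
belongs to $\mathcal A_{b,\rho}$ for $b<1$ and $\rho<\pi$.

\begin{lemma}\label{lem:wave}
There are $c_0>0$ and real functions $P=\ve^2U(x,X)$ and $P^\sharp(x,X)$ with
\[
\|U-Q\|_{3/4,3}\lesssim\ve,\qquad \|\pp_xU\|_{3/4,3}+\|\pp_x^2U\|_{3/4,3}+\|P^\sharp\|_{2/3,1}\lesssim1,
\]
such that, for $A:=G_p(x,P)$, the residuals
\[
R:=\pp_\xi^2G(x,P)-\mathcal D^2P,\qquad R^\sharp:=\pp_\xi^2(AP^\sharp)-\mathcal D^2P^\sharp+2\mathcal DP_\xi
\]
satisfy $\|R\|_{2/3,1}+\|R_\xi\|_{2/3,1}+\|R^\sharp\|_{2/3,1}\le e^{-2c_0/\ve}$.
\end{lemma}

\begin{proof}
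See the Appendix.
\end{proof}

The function $P^\sharp$ is the derivative of the profile with respect to $\sigma$. The approximate solution of \eqref{eq:main} is
\[
p_\ve(t,x):=\ve^2U\big(x,\ve(t-\sigma x)\big).
\]
Lemma~\ref{lem:wave} gives
\begin{equation}\label{eq:A}
A=a+\ve^2B,\qquad \|B-B_0\|_{3/4,3}\lesssim\ve,\qquad |A_t|+|\pp_tp_\ve|\lesssim\ve^3e^{-3\ve|\xi|/4},
\end{equation}
where $B_0:=2g(x,0)Q(X)$.

\section{Analysis of the linearized problem}\label{sec:linear}

We study \eqref{eq:frozen} with the coefficient \eqref{eq:A}. Identity \eqref{eq:energy} allows growth like $e^{C\ve^3t}$, and our task is to exclude it.

\textbf{Notation.} We write $\|\cdot\|_r$ for the norm of $H^r(\R_t;L^2(\R_x))$. If $\phi$ solves \eqref{eq:frozen}, then $v=e^{-\gamma t}\phi_t$ solves $\mathcal L_\gamma v=e^{-\gamma t}f_t$, where
\[
\mathcal L_\gamma v:=(\pp_t+\gamma)^2(Av)-v_{xx}.
\]

We use the following result on the linearized KdV equation.

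\begin{lemma}[Pego and Weinstein \cite{PW}]\label{lem:PW}
Let $0<b<1/\sqrt3$, and consider $\mathcal K=\pp_Y\big(1-\pp_Y^2-3\operatorname{sech}^2(Y/2)\big)$ on $\{y:e^{bY}y\in L^2(\R)\}$. Its only eigenvalue in the closed right half-plane is $0$. This eigenvalue has algebraic multiplicity two, and the kernel is spanned by $\pp_Y\operatorname{sech}^2(Y/2)$.
\end{lemma}

\subsection{A weighted space-time estimate}

\begin{theorem}\label{thm:res}
There is $c_1>0$ such that, for $e^{-c_1/\ve}\le\gamma\le\ve^2$,
\begin{equation}\label{eq:res}
\|v\|_{-1/2}\le C\gamma^{-5}\|\mathcal L_\gamma v\|_{-3/2}
\end{equation}
whenever both norms are finite.
\end{theorem}

\begin{proof}
By Friedrichs' lemma, mollification in $t$ converges in both norms. We may therefore assume that all time derivatives of $v$ and $F=\mathcal L_\gamma v$ lie in $L^2$. The change of variables $(x,t)\mapsto(x,\xi)$ preserves the norms and makes the coefficients periodic in $x$. After a Bloch transform in $x$, it suffices to prove \eqref{eq:res} on $\T\times\R$, uniformly in $\kappa\in[-\pi,\pi]$, for
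\begin{equation}\label{eq:fiber}
H(\theta,\omega)v-\ve^2\omega^2Bv=F,\qquad \theta=\kappa-\sigma s,\quad \omega=s-i\gamma .
\end{equation}
Here $s=-i\pp_\xi=\ve D$ is the time frequency. From now on, $\|v\|_r$ is the norm of $(1+s^2)^{r/2}v$ in $L^2(dx\,dX)$.

\medskip\noindent\textbf{Step 1: separation of frequencies.}
Fix a small $\delta_1>0$ and put $\kappa_0=\mu\delta_1^3/64$. We choose a threshold $\delta$ in two ways.

\textbf{Case I:} $|\kappa|\le\kappa_0$. Take $\delta=\delta_1$. For $\delta/2\le|s|\le2\delta$, both
\[
\theta+K(\omega)=\kappa+K(s)-s+O(\ve)\quad\text{and}\quad\theta-K(\omega)=\kappa-K(s)-s+O(\ve)
\]
are bounded away from zero. By \eqref{eq:cell}, $\|H^{-1}\|\lesssim1$ there. This remains true if $\theta$ and $\omega$ are changed by $O(\ve)$.

\textbf{Case II:} $|\kappa|>\kappa_0$. Take a fixed $\delta$ so small that $\operatorname{dist}(\theta,2\pi\mathbb Z)\ge\kappa_0/2$ and $|\omega|^2\max a\le\kappa_0^2/8$ for $|s|\le2\delta$. Then $\|H^{-1}\|\lesssim1$ for all $|s|\le2\delta$.

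By \eqref{eq:A}, multiplication by $B$ is a convolution in $s$, with kernel dominated by a function $\mathfrak b$ satisfying $\int\mathfrak b(s)e^{2|s|/\ve}ds\lesssim1$. Let $w(s)=\exp(-||s|-\delta|/\ve)$. Since $w(s)\le w(s')e^{|s-s'|/\ve}$, Young's inequality shows that $B$ is bounded for the norms $\|v\|_{\pm1/2}$ and $\|wv\|_{1/2}$.

On the band $\delta/2\le|s|\le2\delta$ we apply $H^{-1}$ to \eqref{eq:fiber}. Off this band, $(1+|s|)w\lesssim e^{-c/\ve}$. Therefore
\[
\|wv\|_{1/2}\lesssim\Theta+\ve^2\|wv\|_{1/2},\qquad \Theta:=\|F\|_{-3/2}+e^{-c/\ve}\|v\|_{-1/2},
\]
and so $\|wv\|_{1/2}\lesssim\Theta$.

Let $E_-,E_0,E_+$ be the projections onto $s<-\delta$, $|s|\le\delta$ and $s>\delta$. If $s$ and $s'$ lie in different ranges, then $1\le w(s')e^{|s-s'|/\ve}$. Hence $\|E_iBE_jv\|_{1/2}\lesssim\|wv\|_{1/2}$ for $i\ne j$. The parts $v_i=E_iv$ thus satisfy
\begin{equation}\label{eq:split}
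Hv_i-\ve^2\omega^2E_iBv_i=F_i,\qquad F_i=E_iF_i,\qquad\|F_i\|_{-3/2}\lesssim\Theta .
\end{equation}

\medskip\noindent\textbf{Step 2: high frequencies.}
For $\psi=\omega^{-1}v_\pm$, equation \eqref{eq:split} reads
\[
-(\pp_x+i\theta)^2\psi-\omega E_\pm A\omega\psi=\omega^{-1}F_\pm .
\]
The first operator is symmetric, since $\theta$ is real. Taking the imaginary part of the inner product with $\psi$ gives
\[
2\gamma\Re(As\psi,\psi)=\Im(\omega^{-1}F_\pm,\psi).
\]
In contrast to \eqref{eq:energy}, this identity contains no derivative of $A$. On the range of $E_\pm$ we have $\pm(as\psi,\psi)\ge c\|\psi\|_{1/2}^2$, while $|(Bs\psi,\psi)|\lesssim\|\psi\|_{1/2}^2$. It follows that
\begin{equation}\label{eq:high}
\|v_\pm\|_{-1/2}\lesssim\gamma^{-1}\Theta .
\end{equation}

\medskip\noindent\textbf{Step 3: low frequencies.}
In Case II, \eqref{eq:split} gives $\|v_0\|_0\lesssim\Theta+\ve^2\|v_0\|_0$, so $\|v_0\|_0\lesssim\Theta$. We now consider Case I.

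For real $\theta$, the operator $-a^{-1}(\pp_x+i\theta)^2$ is self-adjoint and nonnegative in $L^2(a\,dx)$. Since $\operatorname{dist}(\omega^2,[0,\infty))\ge\gamma|\omega|$, we get $\|H^{-1}\|\lesssim(\gamma|\omega|)^{-1}$. Let $\mathcal Y=e^{|X|/3}L^2(\T\times\R)$ and $y=e^{\gamma\xi}v_0\in\mathcal Y$. By \eqref{eq:split} and the decay of $B$,
\begin{equation}\label{eq:low}
\|v_0\|_0\lesssim\gamma^{-2}\Theta+\gamma^{-1}\|y\|_{\mathcal Y}.
\end{equation}

Put $k=\kappa-i\sigma\gamma$, $\lambda=2k/(\mu\ve^3)$ and $\omega=\ve\zeta$. Then $\theta=k-\sigma\omega$, $\Im\lambda<0$ and $|\lambda|\ge\gamma$. Applying $e^{\gamma\xi}H^{-1}$ to \eqref{eq:split} yields
\begin{equation}\label{eq:S}
\|S_\ve(\lambda)y\|_{\mathcal Y}\lesssim\gamma^{-2}\Theta,\qquad S_\ve(\lambda)y:=y-\frac1{2\pi}\int_{\mathcal C}e^{i\zeta X}M_\lambda(\zeta)\widehat{By}(\zeta)\,d\zeta .
\end{equation}
Here $M_\lambda(\zeta)=\ve^2\omega^2H(k-\sigma\omega,\omega)^{-1}$, and $\mathcal C$ is the segment from $(-\delta-i\gamma)/\ve$ to $(\delta-i\gamma)/\ve$. Note that $\widehat{By}$ is holomorphic for $|\Im\zeta|<5/12$.

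Let $\omega=s-ib$ with $|s|\le\delta_1$ and $0<b\le\ve/4$. Lemma~\ref{lem:cell} gives $\Im K=-b[1+\frac\mu2(3s^2-b^2)+O(|\omega|^4)]$. For small $\delta_1$, therefore,
\begin{equation}\label{eq:Im}
\Im(\theta+K)\le\Im k-\tfrac\mu4b(\ve^2+s^2),\qquad \Im(\theta-K)\ge\Im k+\sigma b+\tfrac b2 .
\end{equation}
In particular, $M_\lambda$ has no poles with $\gamma\le b\le\ve/4$. We may thus replace $\mathcal C$ by the path with the same endpoints that descends vertically to $\Im\zeta=-1/4$, follows this line, and ascends again.

With this path fixed, \eqref{eq:S} also defines $S_\ve(\lambda)$ as a holomorphic function on the disc $|\lambda|\le1/16$, as the next bounds show. They hold both in this disc and for the original values of $\lambda$. On the vertical parts, $\|M_\lambda\|\lesssim\ve^2$ by Step 1, so these parts contribute $O(\ve^2)$ to the operator on $\mathcal Y$. On the horizontal part, \eqref{eq:Im} gives
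\[
|\theta+K|\ge c\ve|\omega|^2,\qquad |\theta-K|\ge c\ve .
\]
Also, $|\theta+K|+|\theta-K|\ge2|K|\ge|\omega|$. Hence $|\theta^2-K^2|\ge c\ve|\omega|^3$, and so $\|H^{-1}\|\lesssim\ve^{-4}$ and $\|M_\lambda(\zeta)\|\lesssim|\zeta|^{-1}$.

For bounded $\zeta$ we have $\theta+K=\frac\mu2\ve^3(\lambda+\zeta+\zeta^3+O(\ve^2))$, so $M_\lambda(\zeta)=O(|\lambda|^{-1})$ for large $\lambda$. If $\lambda$ is bounded too, then $\theta-K=-2\ve\zeta+O(\ve^3)$ and
\[
M_\lambda(\zeta)=M^0_\lambda(\zeta)+O(\ve),\qquad M_\lambda^0(\zeta):=-\frac{\zeta\,\Pi}{\mu(\lambda+\zeta+\zeta^3)} .
\]
The symbol $M^0_\lambda$ obeys the same bounds for large $\zeta$ and large $\lambda$. Thus $\mathbf 1_{|\Re\zeta|\le\delta/\ve}M_\lambda-M^0_\lambda\to0$ on $\Im\zeta=-1/4$, uniformly in $\zeta$ and $\lambda$.

Bounded symbols on this line act on $e^{X/4}L^2\subset\mathcal Y$, and $B$ maps $\mathcal Y$ into $e^{X/4}L^2$. Consequently,
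\begin{equation}\label{eq:limit}
\|S_\ve(\lambda)-S_0(\lambda)\|_{\mathcal Y\to\mathcal Y}\to0,\qquad S_0(\lambda):=1-M_\lambda^0(D)B_0,
\end{equation}
uniformly in $\lambda$ and $\gamma$, where $M^0_\lambda(D)$ acts on $e^{X/4}L^2$.

The operator $M^0_\lambda(D)B_0$ maps $\mathcal Y$ into the $x$-independent functions of $e^{X/4}H^2$, so it is compact on $\mathcal Y$. Its norm tends to zero as $|\lambda|\to\infty$ with $\Im\lambda\le0$. If $S_0(\lambda)z=0$, then $z$ is such a function and
\[
(\lambda+D+D^3)z=D\big(3\operatorname{sech}^2(X/2)z\big).
\]
With $Y=-X$, this says $\mathcal Kz=i\lambda z$ and $e^{Y/4}z\in L^2$. By Lemma~\ref{lem:PW}, $S_0(\lambda)$ is invertible for $\Im\lambda\le0$, $\lambda\ne0$, and $\ker S_0(0)=\operatorname{span}Q'$. By continuity and \eqref{eq:limit}, for each fixed $r_1>0$ and small $\ve$, the inverse $S_\ve(\lambda)^{-1}$ is uniformly bounded for all original values of $\lambda$ with $|\lambda|\ge r_1$.

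\medskip\noindent\textbf{Step 4: the double eigenvalue.}
Choose $y_*\notin\operatorname{ran}S_0(0)$ and a bounded functional $\Lambda$ on $\mathcal Y$ with $\Lambda Q'=1$. For $\lambda$ in a small fixed disc and small $\ve\ge0$, the operator
\[
\mathcal G(z,d)=(S_\ve(\lambda)z-d\,y_*,\ \Lambda z)
\]
on $\mathcal Y\times\mathbb C$ has a uniformly bounded holomorphic inverse. Put $(z_\ve(\lambda),d_\ve(\lambda))=\mathcal G^{-1}(0,1)$. Then $d_\ve\to d_0$ uniformly, and every $z\in\mathcal Y$ satisfies
\begin{equation}\label{eq:border}
\big(z-(\Lambda z)z_\ve,\ -(\Lambda z)d_\ve\big)=\mathcal G^{-1}(S_\ve z,0).
\end{equation}
In particular, $\|z\|_{\mathcal Y}\lesssim(1+|d_\ve|^{-1})\|S_\ve z\|_{\mathcal Y}$.

The function $d_0$ vanishes to order at most two at $0$. Otherwise, $\tilde z(\lambda)=M^0_\lambda(D)B_0z_0(\lambda)$ would equal $z_0(\lambda)+O(\lambda^3)$ and satisfy $(i\lambda-\mathcal K)\tilde z=O(\lambda^3)$ in distributions. Its Taylor coefficients lie in $e^{X/4}L^2$, and $\tilde z(0)=Q'$. They would give a Jordan chain of length three, contrary to Lemma~\ref{lem:PW}.

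Next, consider $z^\sharp(\lambda)=\ve^{-3}(P_\xi-ikP^\sharp)=U_X-\frac i2\mu\lambda P^\sharp$. By the definitions in Lemma~\ref{lem:wave},
\[
\big[\pp_\xi^2A-(\mathcal D+ik)^2\big]z^\sharp=\ve^{-3}\big[R_\xi-ikR^\sharp+k^2(P_\xi-2\mathcal DP^\sharp-ikP^\sharp)\big].
\]
The Fourier transform of the left side is $H(\widehat{z^\sharp}-M_\lambda\widehat{Bz^\sharp})$. Multiply by $(2\pi)^{-1}e^{i\zeta X}H^{-1}$ and integrate over $\mathcal C$. Since $\|z^\sharp\|_{2/3,1}\lesssim1$, the integral of the first term is $z^\sharp+O(e^{-\delta/\ve})$ in $\mathcal Y$. Since $\|H^{-1}\|\lesssim\ve^{-4}$ on $\mathcal C$, we find that $S_\ve z^\sharp$ is the sum of two holomorphic functions, one of size $O(e^{-c/\ve})$ and one divisible by $\lambda^2$.

By \eqref{eq:border}, the same is true of $(\Lambda z^\sharp)d_\ve$. As $\Lambda z^\sharp=1+O(\ve)+O(\lambda)$, Cauchy's estimates give
\[
|d_\ve(0)|+|d_\ve'(0)|\lesssim e^{-c/\ve}.
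\]
Hence $d_0(0)=d_0'(0)=0$, and $d_\ve''(0)\to d_0''(0)\neq0$. For small fixed $r_1$ and $c_1$, Taylor's formula yields $|d_\ve(\lambda)|\ge c|\lambda|^2\ge c\gamma^2$ whenever $\gamma\le|\lambda|\le r_1$.

Together with Step 3, this shows $\|y\|_{\mathcal Y}\lesssim\gamma^{-2}\|S_\ve(\lambda)y\|_{\mathcal Y}$ throughout Case I. From \eqref{eq:high}--\eqref{eq:S} we obtain $\|v\|_{-1/2}\lesssim\gamma^{-5}\Theta$ in both cases. After decreasing $c_1$, the term $\gamma^{-5}e^{-c/\ve}\|v\|_{-1/2}$ is absorbed on the left.
\end{proof}

\subsection{Stability of the linear initial value problem}

\begin{theorem}\label{thm:lin}
Let $\ve^{-2}\le T\le e^{c_1/\ve}$ and $1\le T'\le T$. Every finite-energy solution of \eqref{eq:frozen} on $(0,T')$ with $\phi(0)=0$ satisfies
\[
\|\phi\|_{L^2((0,T')\times\R)}\le CT^6\big(\|\phi_t(0)\|_{L^2(\R)}+\|f\|_{L^2((0,T')\times\R)}\big).
\]
\end{theorem}

\begin{proof}
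Identity \eqref{eq:energy} controls $\phi$ and $\phi_t$ in $L^2$ for $0\le t\le1$. After multiplying $\phi$ by a cutoff in time, we may assume that $\phi$ and $f$ vanish for $t\le1/2$. Extend $f$ by zero for $t>T'$, and continue $\phi$ as a solution. By \eqref{eq:energy} and \eqref{eq:A}, $e^{-\ve^2t}\phi_t\in L^2(\R^2)$.

We lower the exponent to $\gamma=1/T$ in finitely many steps. Suppose that $v=e^{-\gamma't}\phi_t$ has $\|v\|_{-1/2}<\infty$ for some $\gamma'\in[\gamma,\ve^2]$. For $0<\alpha\le1$ and $j\ge1$, let $w_j(t)=\exp(\alpha j\tanh(t/j))$. Each $w_j$ is bounded, and the derivatives of $\log w_j$ are $O(\alpha)$ uniformly in $j$. Hence
\[
\|\mathcal L_{\gamma'}(w_jv)-w_j\mathcal L_{\gamma'}v\|_{-3/2}\lesssim\alpha\|w_jv\|_{-1/2}.
\]
For $\alpha\le c\gamma^5$, Theorem~\ref{thm:res} gives $\|w_jv\|_{-1/2}\lesssim\gamma^{-5}\|w_je^{-\gamma't}f_t\|_{-3/2}$. The right side is bounded in $j$, because $f$ has compact support in time. Thus $\|e^{\alpha t}v\|_{-1/2}<\infty$.

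Repeating this, we reach $\gamma$, and Theorem~\ref{thm:res} gives $\|e^{-\gamma t}\phi_t\|_{-1/2}\lesssim T^5\|f\|_0$. Finally, $e^{-\gamma t}\phi=(\pp_t+\gamma)^{-1}(e^{-\gamma t}\phi_t)$ has $L^2$ norm at most $CT^6\|f\|_0$, and $e^{-\gamma t}\ge e^{-1}$ on $[0,T]$.
\end{proof}

\section{Stability analysis of the nonlinear problem}\label{sec:nonlinear}

We use the standard local theory \cite{HKM,Majda}. If $(p_0,p_1)\in H^3(\R)\times H^2(\R)$ and $\|p_0\|_{L^\infty}$ is small, then \eqref{eq:main} has a unique local solution with $(p,p_t)$ continuous in $H^3\times H^2$, and $p$ is of class $C^2$. Since the principal coefficient depends only on $(x,p)$, the solution continues as long as $p$ stays small and $p_t,p_x$ stay bounded.

Write $q=p-p_\ve$ and $\|\cdot\|_*=\|\cdot\|_{L^2(\R)}+\|\cdot\|_{L^\infty(\R)}$, and set
\[
m(t):=\sup_{0\le t'\le t}\big(\|q(t')\|_*+\|q_t(t')\|_*+\|q_x(t')\|_*\big).
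\]
By Lemma~\ref{lem:wave}, the residual of $p_\ve$ satisfies $\|R(t)\|_*\le e^{-c_0/\ve}$.

Theorem~\ref{thm:lin} controls only the time integral of $q$. The next lemma recovers the derivatives without an exponential factor.

\begin{lemma}\label{lem:char}
Suppose that $p$ exists on $[0,t]$, with $m(t)\le\ve$ and $t\,m(t)\le1$. Then
\[
\|q_t(t)\|_*+\|q_x(t)\|_*\lesssim m(0)+\|q(t)\|_*+\int_0^t\big(\|q\|_*+m^2+e^{-c_0/\ve}\big)\,dt' .
\]
\end{lemma}

\begin{proof}
We use gradient variables of the type introduced in \cite{Lax,CY}. Let $\nu(x,p)=G_p(x,p)^{1/2}$, with partial derivatives $\nu_x$ and $\nu_p$, and define
\[
\ell_\pm=\nu\pp_t\mp\pp_x,\quad Y_\pm=\nu p_t\pm p_x,\quad \Phi(x,p)=\int_0^p\frac{\nu_x}{2\sqrt\nu}\,dp',\quad Z_\pm=\sqrt\nu\,Y_\pm\pm\Phi .
\]
For any small $C^2$ function with $\pp_t^2G(x,p)-p_{xx}=r$, differentiation gives
\[
\ell_\pm p=Y_\mp,\qquad \ell_\pm Y_\pm=r-(\pm\nu_x+\nu_pY_\pm)\frac{Y_++Y_-}{2\nu}.
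\]
The terms containing $Y_\mp$ cancel in $\ell_\pm Z_\pm$, leaving
\begin{equation}\label{eq:riccati}
\ell_\pm Z_\pm=\sqrt\nu\,r+\Psi_\pm(x,p,Z_\pm),\qquad \Psi_\pm=\mp\frac{\nu_x}{\sqrt\nu}Y_\pm-\frac{\nu_p}{2\sqrt\nu}Y_\pm^2-\Phi_x,
\end{equation}
where $Y_\pm=(Z_\pm\mp\Phi)/\sqrt\nu$. With $\ell_\pm$ and $\pp_t$ acting on the composite function $\nu(x,p(t,x))$, we have
\[
\pp_Z\Psi_\pm=-\frac{\pm\nu_x+\nu_pY_\pm}\nu=-\frac{\ell_\mp\nu}\nu=\frac{\ell_\pm\nu}\nu-2\pp_t\nu .
\]

Let $n=\nu(x,p_\ve)$ and $z_\pm=(Z_\pm[p]-Z_\pm[p_\ve])/n$. Then $|q|+|z_+|+|z_-|$ is comparable to $|q|+|q_t|+|q_x|$. Subtract \eqref{eq:riccati} for $p_\ve$ from \eqref{eq:riccati} for $p$. Since $Z_\pm[p_\ve]$ and its time derivative are bounded, we obtain
\begin{equation}\label{eq:z}
\ell_\pm z_\pm=-2n_tz_\pm+O\big(|q|+z_\pm^2+|R|\big),
\end{equation}
where $\ell_\pm$ now refers to the exact solution.

Along a characteristic $dx/dt=\mp1/\nu$, we have $d\xi/dx=\mp\nu-\sigma=\mp\sqrt a-1+O(\ve)$. Because $a$ is not constant, $\langle\sqrt a\rangle<\langle a\rangle^{1/2}=1$. Thus, for both families, $\xi$ decreases by at least $c$ whenever $x$ increases by one, and $|d\xi/dx|\lesssim1$. By \eqref{eq:A},
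\begin{equation}\label{eq:cross}
\int\big(|n_t|+|\pp_tp_\ve|\big)\,dt\lesssim\ve^3\sum_{j\in\mathbb Z}e^{-c\ve|j|}\lesssim\ve^2
\end{equation}
along every characteristic, whatever its length.

The Jacobian $J$ of the characteristic flow satisfies
\[
\frac d{dt}\log(\nu J)=\frac{\pp_t\nu}\nu=O\big(|\pp_tp_\ve|+|q_t|\big).
\]
By \eqref{eq:cross} and $t\,m(t)\le1$, both $J$ and $J^{-1}$ are bounded. The integrating factor in \eqref{eq:z} is bounded by \eqref{eq:cross} as well. Integrating \eqref{eq:z} along characteristics and taking $L^2$ and $L^\infty$ norms proves the lemma.
\end{proof}

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:G}. There are $\ve_0,c_*,C>0$, depending only on $G$, with the following property. Let $0<\ve\le\ve_0$ and $\ve^{-2}\le T\le e^{c_*/\ve}$, and let $(p_0,p_1)\in H^3(\R)\times H^2(\R)$ satisfy
\[
\eta:=\|p_0-p_\ve(0)\|_*+\|\pp_x(p_0-p_\ve(0))\|_*+\|p_1-\pp_tp_\ve(0)\|_*\le T^{-24}.
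\]
Then the solution of \eqref{eq:main} exists and is of class $C^2$ on $[0,T]\times\R$, and
\[
\sup_{0\le t\le T}\big(\|p-p_\ve\|_*+\|\pp_t(p-p_\ve)\|_*+\|\pp_x(p-p_\ve)\|_*\big)\le CT^{11}\big(\eta+e^{-24c_*/\ve}\big).
\]
In particular, \eqref{eq:result} holds with $c=c_*$ for the nonempty open set of data with $\eta<e^{-24c_*/\ve}$.
\end{theorem}

\begin{proof}
Take $c_*=\min\{c_1,c_0/24\}$ and put $\eta_0=\eta+e^{-24c_*/\ve}\le2T^{-24}$. We use a continuity argument.

\medskip\noindent\textbf{Step 1: the initial interval.}
Since $\|q(t)\|_*\le\eta+\int_0^tm\,dt'$, Lemma~\ref{lem:char} and Gr\"onwall's inequality give $m(t)\lesssim\eta_0$ for $t\le1$, as long as $m(t)\le\ve$. Hence the solution exists on $[0,1]$, and $m(1)\le\frac12T^{-12}$. Now let $T'\in[1,T]$ be such that the solution exists on $[0,T']$ and $m:=m(T')\le T^{-12}$.

\medskip\noindent\textbf{Step 2: the weak norm.}
Let $\mathcal N=G(x,p_\ve+q)-G(x,p_\ve)-Aq$. Then $\|\pp_t\mathcal N\|_{L^2(\R)}\lesssim m^2$ and $\pp_t^2(Aq+\mathcal N)-q_{xx}=-R$. Therefore $\phi=\int_0^tq\,dt'$ solves \eqref{eq:frozen} with
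\[
f=\pp_t(Aq+\mathcal N)\big|_{t=0}-\pp_t\mathcal N-\int_0^tR\,dt' .
\]
The $L^2((0,T')\times\R)$ norm of $f$ is at most $CT^2(\eta_0+m^2)$. Theorem~\ref{thm:lin} gives
\[
\|\phi\|_{L^2((0,T')\times\R)}\lesssim T^8(\eta_0+m^2).
\]

\medskip\noindent\textbf{Step 3: the strong norm.}
Let $0<h\le1$ and $t\in[0,T']$. Average $q=\phi_t$ in time against a nonnegative bump of integral one, scaled to an interval of length $h$ in $[0,T']$ that contains $t$. The average differs from $q(t)$ by at most $hm$ in $\|\cdot\|_*$, and its Lipschitz constant is at most $m$. After an integration by parts, its $L^2$ norm is at most $Ch^{-3/2}\|\phi\|_{L^2((0,T')\times\R)}$. Using $\|u\|_{L^\infty}\le h\|u_x\|_{L^\infty}+h^{-1/2}\|u\|_{L^2}$, we find
\[
\|q(t)\|_*\lesssim hm+h^{-2}T^8(\eta_0+m^2).
\]
Lemma~\ref{lem:char} now yields $m\lesssim Thm+h^{-2}T^9(\eta_0+m^2)$. With $h=c/T$ and $c$ small, this becomes $m\lesssim T^{11}(\eta_0+m^2)$.

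Since $T^{11}m\le T^{-1}\le\ve^2$, the quadratic term is absorbed, and
\[
m\le CT^{11}\eta_0\le\tfrac12T^{-12}.
\]
This improves the assumed bound. By continuity and the continuation criterion, we may take $T'=T$. The last assertion follows from $U=Q+O(\ve)$ and $(p_\ve(0),\pp_tp_\ve(0))\in H^3\times H^2$.
\end{proof}

\begin{remark}
The variation of $a$ enters twice. It gives $\mu>0$, so the wave outruns the long linear waves, as expressed by \eqref{eq:Im}. It also gives $\langle\sqrt a\rangle<1$, so the forward characteristics outrun the wave and cannot accumulate on its front, as expressed by \eqref{eq:cross}. Lemma~\ref{lem:char} differentiates $G$ in $x$, and for this reason the proof does not apply to discontinuous layers.
\end{remark}

\setcounter{equation}{0}\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix}

We prove Lemma~\ref{lem:wave}. In order to differentiate with respect to the slowness, we construct profiles $\tau^2U(x,\tau\xi)$ with slowness $\sigma(\tau)$ for a parameter $\tau$, and set $\tau=\ve$ at the end. Put $f_\tau(U)=g(x,\tau^2U)U^2$. As a function of $(x,X)$, the residual is
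\begin{equation}\label{eq:Rtau}
R_\tau=\tau^2\big[H(-\sigma(\tau)\tau D,\tau D)U-\tau^4D^2f_\tau(U)\big].
\end{equation}
We allow complex $\tau$ with $|\tau|\le2\ve$. By \eqref{eq:N}, the residual vanishes formally if $U=(1+D^2)^{-1}N(\tau D,\tau)f_\tau(U)$. Since $N$ is defined only near the origin, we truncate its argument.

\medskip\noindent\textbf{The truncated problem.}
Let $L=r_0/\ve$ with $r_0>0$ small and fixed, and set
\[
\vartheta(\zeta)=\zeta+\log(1+e^{-\zeta-L})-\log(1+e^{\zeta-L}).
\]
This function is odd and is real on $\R$. On $|\Im\zeta|<3/4$ it is holomorphic, with $|\vartheta|\lesssim\min\{|\zeta|,L\}$, and $|\vartheta-\zeta|\lesssim e^{-L/2}$ when $|\Re\zeta|\le L/2$. Thus
\[
\mathcal M_\tau:=(1+D^2)^{-1}N(\tau\vartheta(D),\tau)=-\mu^{-1}(1+D^2)^{-1}\Pi+O(\ve)
\]
as operators on $\mathcal A_{3/4,3}$. We seek $U$ and a scalar $d$ with
\begin{equation}\label{eq:fixed}
U-\mathcal M_\tau f_\tau(U)=d\,Q',\qquad \iint(U-Q)Q'\,dx\,dX=0 .
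\end{equation}

At $\tau=0$, a solution is $(Q,0)$, and the linearization of the left side of the first equation is $1+\mu^{-1}(1+D^2)^{-1}\Pi B_0$. Its second term maps $\mathcal A_{3/4,3}$ into the $x$-independent functions of $\mathcal A_{7/8,3}$ and gains two derivatives. It is therefore compact, by Montel's theorem. The kernel of the linearization consists of the decaying solutions of $z-z''+2(\bar g/\mu)Qz=0$, so it is spanned by $Q'$. The functional $z\mapsto\iint B_0Q'z$ annihilates its range and takes the value $2\bar g\int Q(Q')^2\ne0$ on $Q'$. Hence the linearization of \eqref{eq:fixed} in $(U,d)$ is invertible.

The contraction principle gives a solution $(U_\tau,d_\tau)=(Q,0)+O(\ve)$, holomorphic in $\tau$ and real for real $\tau$.

\medskip\noindent\textbf{Vanishing of $d_\tau$.}
For real $\tau$, the operator $\mathcal M_\tau$ is real and symmetric, and it commutes with $\pp_X$. Multiply the first equation of \eqref{eq:fixed} by $\pp_Xf_\tau(U_\tau)$ and integrate. Both terms on the left vanish, so
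\[
0=d_\tau\Big(2\bar g\int Q(Q')^2\,dX+O(\ve)\Big).
\]
Thus $d_\tau=0$ for real $\tau$, and then for all $\tau$. Since $N$ gains two derivatives in $x$, the identity $U_\tau=\mathcal M_\tau f_\tau(U_\tau)$ also bounds $\pp_xU_\tau$ and $\pp_x^2U_\tau$ in $\mathcal A_{3/4,3}$.

\medskip\noindent\textbf{Estimate of the residuals.}
Insert this identity in \eqref{eq:Rtau}. Then $R_\tau$ is a Fourier multiplier applied to $f_\tau(U_\tau)$. Its symbol, as an operator on $H^1(\T)$, is $O(1+|\zeta|^2)$ on the strip. For $|\Re\zeta|\le L/2$, by \eqref{eq:N}, the symbol equals
\[
\tau^2(1+\zeta^2)^{-1}H(-\sigma(\tau)\tau\zeta,\tau\zeta)\big[N(\tau\vartheta(\zeta),\tau)-N(\tau\zeta,\tau)\big]=O(e^{-L/2}).
\]
Since $\|f_\tau(U_\tau)\|_{3/4,3}\lesssim1$, it follows that $\|R_\tau\|_{3/4,2}\lesssim e^{-L/3}$.

Finally, set $U=U_\ve$ and
\[
P^\sharp=\frac1{\sigma'(\ve)}\pp_\tau\big[\tau^2U_\tau(x,\tau\xi)\big]_{\tau=\ve}=\frac{\ve}{\sigma'(\ve)}\big(2U+XU_X+\ve\,\pp_\tau U_\tau|_{\tau=\ve}\big).
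\]
Differentiating the definition of the residual gives $R^\sharp=\sigma'(\ve)^{-1}\pp_\tau[R_\tau(x,\tau\xi)]_{\tau=\ve}$. We have $\sigma'(\ve)=-\mu\ve+O(\ve^3)$, and $X\pp_X$ maps $\mathcal A_{3/4,2}$ boundedly into $\mathcal A_{2/3,1}$. Cauchy's estimates in $\tau$ therefore give $\|P^\sharp\|_{2/3,1}\lesssim1$ and $\|R^\sharp\|_{2/3,1}\lesssim\ve^{-2}e^{-L/3}$. The lemma follows with $c_0=r_0/8$. \qed

\end{document}
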